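\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\Alex}{\operatorname{Alex}}
\newcommand{\dis}{\operatorname{dis}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Codimension two singular sets]{Sharp Estimates on the Codimension Two Singular Sets of Alexandrov Spaces}
\author{Claude}
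\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $n$-dimensional Alexandrov space with curvature $\ge-1$. Li and Naber proved packing and measure estimates for the quantitative singular sets $\cS^k_\epsilon(X)$, and made two conjectures on how the constants depend on $\epsilon$. We prove both conjectures for $k=n-2$. That is, $\cH^{n-2}(\cS^{n-2}_\epsilon\cap B_1)\le C(n)\epsilon^{-1}$, and the estimate is summable over the dyadic values of $\epsilon$. The exponent is optimal, and no assumption is made on volume, boundary or smoothability. The proof goes through a weighted packing estimate whose constants depend only on $n$. It also shows that every Alexandrov space without boundary has locally finite metric-measure curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\Alex^n(-K)$ for the class of $n$-dimensional Alexandrov spaces with curvature $\ge-K$, where $n\ge2$. This paper determines how large the codimension two singular set of such a space can be, in terms of the strength of its singularities. We use the quantitative stratification of Li and Naber \cite{LN}.

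\begin{definition}[Quantitative singular sets]
A ball $B_r(x)$ is \emph{$(k,\epsilon)$-splitting} if its Gromov--Hausdorff distance to an $r$-ball in some product $\R^k\times Z$ is at most $\epsilon r$. We set
\[
\cS^k_{\epsilon,r}=\{x: B_r(x)\text{ is not $(k+1,\epsilon)$-splitting}\},\qquad
\cS^k_\epsilon=\bigcap_{0<r\le1}\cS^k_{\epsilon,r}.
\]
\end{definition}

\begin{theorem}[Li--Naber \cite{LN}]\label{t:LN}
There are $C(n,\epsilon)$ and $\beta(n,\epsilon)\in(0,\frac12]$ such that the following holds for $(X,p)\in\Alex^n(-1)$. If the balls $B_{r_i}(x_i)$ are disjoint, $r_i\le1$ and $x_i\in\cS^k_{\epsilon,\beta r_i}\cap B_1(p)$, then $\sum r_i^k\le C$. In particular $\cH^k(\cS^k_\epsilon\cap B_1(p))\le C$.
\end{theorem}

Conjecture 1.1 of \cite{LN} states that the last constant can be taken to be $C(n)\epsilon^{1-(n-k)}$. Conjecture 1.2 is a stronger, summable form of this bound. The first case in which $\epsilon$ appears is $k=n-2$. There the singular set carries a part of the scalar curvature, so the conjectures are tied to Petrunin's estimate $\int_{B_1}\Sc\le C(n)$ for smooth manifolds with $\sec\ge-1$ \cite{Pet}.

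For noncollapsed limits of such manifolds, a bound on the total angle defect follows from \cite{Pet} and the convergence theorem of Lebedeva and Petrunin \cite{LP}. Not every Alexandrov space is such a limit. Li \cite{Li} recently bounded the scalar curvature integral by $C(n,\eta)$ for spaces that are smooth away from the boundary and the $(n-2,\eta)$-singular points, and pointed to dense sets of weak singularities as the obstacle to going further. Jiang and Li \cite{JL} obtained bounds that are linear in the volume deficit, for smooth manifolds and cones over them. Our results hold on every Alexandrov space.

\begin{theorem}[Weighted packing estimate]\label{t:pack}
There are $C(n),\beta(n)>0$ such that the following holds for $(X,p)\in\Alex^n(-1)$. Let $B_{r_i}(x_i)$ be disjoint balls with $x_i\in B_1(p)$ and $r_i\le1$, and put $v_i=r_i^{-n}\cH^n(B_{r_i}(x_i))$. If $x_i\in\cS^{n-2}_{\epsilon_i,s_i}$ for some $s_i\le\beta v_ir_i$, then
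\[
\sum_i v_i\,\epsilon_i\,r_i^{n-2}\le C(n).
\]
\end{theorem}

Here each ball has its own $\epsilon_i$, and $\beta$ does not depend on them. If $\cH^n(B_1(p))\ge v$, then the case $k=n-2$ of Theorem \ref{t:LN} holds with $C=C(n)/(v\epsilon)$ and $\beta=c(n)v$. The weights $v_i$ disappear as the radii tend to zero, so the next theorem needs no volume bound.

\begin{theorem}[Hausdorff measure estimate]\label{t:meas}
For every $(X,p)\in\Alex^n(-1)$ and $\epsilon>0$,
\begin{gather}
\cH^{n-2}\big(\cS^{n-2}_\epsilon\cap B_1(p)\big)\le C(n)\,\epsilon^{-1},\label{e:c1}\\
\sum_{j=0}^\infty 2^{-j-1}\,\cH^{n-2}\Big(\big(\cS^{n-2}_{2^{-j-1}}\setminus\cS^{n-2}_{2^{-j}}\big)\cap B_1(p)\Big)\le C(n).\label{e:c2}
\end{gather}
If $\partial X=\varnothing$, then also $\int_{B_1(p)}\theta\,d\cH^{n-2}\le C(n)$, where $1-\theta(x)/2\pi$ is the volume density at $x$.
\end{theorem}

These are the two conjectures of \cite{LN} for $k=n-2$. When the tangent cone at $x$ splits off $\R^{n-2}$, the number $\theta(x)$ is its angle defect. Section \ref{s:sharp} shows that the power of $\epsilon$ is optimal in both theorems.

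Both theorems follow from an estimate on bi-Lipschitz distortion. Let $\dis(x,r)$ be the smaller of $1$ and the infimum of those $\epsilon$ for which $B_r(x)$ is $(1+\epsilon)$-bi-Lipschitz to an open subset of $\R^n$. It is nondecreasing in $r$.

\begin{theorem}[Distortion estimate]\label{t:dis}
Let $(X,p)\in\Alex^n(-1)$ have no boundary. For disjoint balls $B_{r_i}(x_i)$ with $x_i\in B_1(p)$ and $r_i\le1$, and with $v_i$ as above,
\begin{equation}\label{e:main}
\sum_i v_i\,\dis\big(x_i,\beta(n)v_ir_i\big)\,r_i^{n-2}\le C(n).
\end{equation}
\end{theorem}

\begin{corollary}[Volume deficit estimate]\label{c:mm}
If $\partial X=\varnothing$ and $\cH^n(B_1(p))\ge v$, then for $0<r\le1$
\[
\int_{B_1(p)}\Big|1-\frac{\cH^n(B_r(x))}{\omega_nr^n}\Big|\,d\cH^n(x)\le C(n,v)\,r^2 ,
\]
where $\omega_n$ is the volume of the Euclidean unit ball.
\end{corollary}

In the language of Kapovitch, Lytchak and Petrunin \cite{KLP}, $X$ has locally finite mm-curvature. They proved this for surfaces. In higher dimensions, the vanishing of the mm-boundary \cite{BMS} is the corresponding statement at order $o(r)$.

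\begin{remark}
We do not prove the conjectures of \cite{LN} for $k\le n-3$. Also, the weights $v_i$ mean that Theorem \ref{t:pack} does not replace Theorem \ref{t:LN} for collapsed balls. Theorem \ref{t:LN} is used in our proof, but only for values of $\epsilon$ that depend on $n$ alone.
\end{remark}

\section{Outline of the Proof}

Consider first an almost Euclidean ball. Let $\alpha(x,r)$ measure how far the squared distance on $B_r(x)$ is from a Euclidean one. In Section \ref{s:charts} we build a chart $F$ with concave components and distortion linear in $\alpha$. We then apply the \emph{linearized} scalar curvature operator to the metric tensor $g$ of this chart:
\[
\cT=\partial_i\partial_jg_{ij}-\Delta\tr g .
\]
The distribution $\cT$ is defined for any bounded $g$, and its integral against a cutoff function is bounded.

The main point is that $\cT$ dominates $\alpha$ at every smaller scale. On a small ball there is a better chart with convex components, and the transition map $u$ from $F$ to this chart also has convex components. The change of chart therefore contributes $\sum_k\big((\Delta u_k)^2-|\nabla^2u_k|^2\big)\ge0$ to $\cT$. This leads to
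\[
\alpha(x,r/L)\le\eta\,\alpha(x,r)+Cr^2\,(\cT*\chi_r)(F(x))+CKr^2,
\]
with $L$ fixed and $\eta$ as small as we like. Integration gives $\int\alpha(x,r)\,dx\le Cr^2$. No smoothness is needed, and the singular points may be dense.

It remains to sum over a Whitney covering. The sum of $r^{n-2}$ over this covering diverges logarithmically along a codimension two cone. We show in Section \ref{s:lin} that the flatness of a Whitney ball is bounded linearly by the defect in the Laplacian comparison for $n-1$ independent distance functions. These defects are summable over scales. In Section \ref{s:pack} we find suitable base points by slicing, and we treat collapsed Whitney balls by passing to a cyclic cover.

Several ideas come from earlier work. The construction of concave functions and the passage to convex functions in a chart adapt Perelman's \cite{Pe2,Pe3}. The sign above is a weak form of the Gauss formula for the corner surfaces of \cite{Pet}. A bi-Lipschitz estimate with linear error, in terms of volume, appears in \cite{JL}. The absorption argument follows Simon \cite{Si}. The slicing is from \cite{LN}, and the summation of a monotone quantity along a singular axis is modeled on \cite{CJN}.

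\section{Strainers and Splitting}

Constants $C,c$ depend only on $n$ and on parameters already fixed, and $\Psi(\delta)$ denotes a quantity tending to $0$ with $\delta$. We write $D_r$ for the $r$-ball about $0$ in $\R^n$, and $d_z=d(z,\cdot)$, $q_z=d_z^2/2$. A function is $\lambda$-concave if $f''\le\lambda$ along unit speed geodesics in its domain. Let $X\in\Alex^n(-K)$ with $0<K\le1$. Besides Toponogov and Bishop--Gromov comparison, we use the following facts.

\smallskip\noindent\textbf{(F1)} \cite{LS} For vectors $\xi_i$ in a tangent cone $T_x$ and $\lambda_i\ge0$, we have $\sum\lambda_i\lambda_j\langle\xi_i,\xi_j\rangle\ge0$.

\smallskip\noindent\textbf{(F2)} \cite[\S\S5, 9]{BGP} If $B_r(p)$ is $(k,\delta)$-splitting and $Kr^2\le\delta$, then $p$ has a $(k,\Psi(\delta))$-strainer of length $r/2$. Suppose that $p$ has a $(k,\delta)$-strainer $(a_i,b_i)$ of length $1/\delta$ and that $K\le\delta^2$. Then the strainer map $G=(d_{a_1},\dots,d_{a_k})$ is $(1+\Psi)$-Lipschitz and $(1-\Psi)$-open on $B_{300}(p)$, and its derivative along a geodesic oscillates by at most $\Psi$. If $k=n$, it is $(1+\Psi)$-bi-Lipschitz. As $\delta\to0$, rescalings by factors $\ge1$ at points of $B_{100}(p)$ subconverge to products $\R^k\times Z$, and the normalized maps $G$ converge to the projection.

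\smallskip\noindent\textbf{(F3)} \cite{OS,KS} In a bi-Lipschitz chart there is a measurable metric tensor, which computes $\cH^n$ and the gradients of Lipschitz functions almost everywhere. We have $|\nabla q_w|^2=2q_w$ a.e. If $\partial X=\varnothing$, then
\[
\sigma_w=n(1+Kd_w^2)\,\cH^n-\Delta q_w
\]
is a nonnegative Radon measure.

\smallskip\noindent\textbf{(F4)} \cite[Corollary 5.2]{LN} For each $\delta>0$ there is $\delta'>0$ with the following property. If $K\le\delta'$, $t\le1$ and $B_{5t}(x)$ is $(k,\delta')$-splitting, then $B_r(x')$ is $(k,\delta)$-splitting for all $x'\in B_t(x)$ and $r\le t$.

\smallskip\noindent\textbf{(F5)} \cite[Lemma 6.1]{LN} For each $\epsilon>0$ there are $\beta,N$ such that the following holds if $\delta$ in (F2) is small. A disjoint family of balls $B_{r_i}(x_i)$ with $r_i\le1$, whose centers $x_i\in\cS^k_{\epsilon,\beta r_i}\cap B_2(p)$ lie on one fiber of $G$, has at most $N$ members.

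\smallskip\noindent\textbf{(F6)} \cite[\S4]{LeN} If a length space is locally isometric to $X$ and $\bar B_r(p)$ is compact, then Toponogov comparison holds in $B_{cr}(p)$. The strainer arguments are local and apply in this ball.

\smallskip
We record two consequences. First, if $\partial X=\varnothing$, then
\begin{equation}\label{e:sigma}
\int_{B_1(w)\setminus\{w\}}d_w^{-n}\,d\sigma_w\le C .
\end{equation}
Indeed, let $\zeta$ be a cutoff equal to $1$ on $[2t,1]$ and to $0$ outside $[t,2]$. Testing $\sigma_w$ with $d_w^{-n}\zeta(d_w)$ gives $\int\big(nKd_w^{2-n}\zeta+d_w^{1-n}\zeta'\big)d\cH^n$, which is bounded independently of $t$.

Second, the function
\[
\rho_{k,\delta}(x)=\min\Big\{\tfrac1{10},\ \inf\{r+d(x,x'):B_r(x')\text{ is not $(k,\delta)$-splitting}\}\Big\}
\]
is $1$-Lipschitz, and $B_r(x)$ is $(k,\delta)$-splitting for $r<\rho_{k,\delta}(x)$. By (F4), if $K\le\delta'$ then
\begin{equation}\label{e:rho}
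x\in\cS^{k-1}_{\delta',r}\qquad\text{whenever}\qquad 5\rho_{k,\delta}(x)<r\le\tfrac12 .
\end{equation}

\section{Flatness and Concave Charts}\label{s:charts}

In this section and the next, the ambient space is either an $X\in\Alex^n(-K)$ without boundary, or a covering of an open subset of such an $X$ with the lifted length metric.

\begin{definition}[Flatness]
A ball $B_r(p)$ is \emph{$\delta$-Euclidean} if $Kr^2\le\delta$ and the ball $B_{10r}(p)$ has compact closure, satisfies Toponogov comparison, and admits a $(1+\delta)$-bi-Lipschitz map $\Phi$ onto an open subset of $\R^n$. The \emph{error} of a map $y$ into $\R^n$ is $\sup_{a,b}\big|d(a,b)^2-|y(a)-y(b)|^2\big|$. We define
\[
\alpha(p,r)=Kr^2+r^{-2}\inf\{\text{error of }y\ :\ y\colon B_r(p)\to\R^n\}.
\]
\end{definition}

A \emph{sub-ball} of $B_r(p)$ is a ball $B_s(x)$ with $d(p,x)+s\le r$. If $B_r(p)$ is $\delta$-Euclidean, then so are its sub-balls, and
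\[
\alpha(x,s)\le C\delta,\qquad \alpha(x,s)\le(r/s)^2\alpha(p,r).
\]
The function $\alpha(\cdot,s)$ is lower semicontinuous. We always take $\delta$ small.

A point of $\R^n$ depends in a Lipschitz way on its squared distances to the vertices of a nondegenerate simplex. Hence two maps of error $\le\alpha$, defined on a bounded set that contains a $\delta$-Euclidean ball of radius $s$, agree up to a rigid motion and $C(s)\alpha$. We call this \emph{rigidity}.

\begin{lemma}[Linear estimate]\label{l:chart}
There is $c_0(n)>0$ such that the following holds. Let $B_1(p)$ be $\delta$-Euclidean and $\alpha=\alpha(p,1)$. Then there are $y\colon B_{c_0}(p)\to\R^n$ and $\phi\colon B_{c_0}(p)\to\R$, vanishing at $p$, such that
\begin{enumerate}
\item[(a)] $y$ is $(1+C\alpha)$-bi-Lipschitz, so $\dis(p,c_0)\le C\alpha$;
\item[(b)] $\phi$ is $C\alpha$-Lipschitz, and $\phi+b\cdot y$ is concave for every $b\in\R^n$ with $|b|\le1$;
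\item[(c)] $q_z-\frac12|y-y(z)|^2$ is $C\alpha$-Lipschitz for every $z\in B_{c_0}(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(Step 1.) Assume $\Phi(p)=0$. Choose $y^0\colon B_1(p)\to\R^n$ with error $\le\alpha$. By rigidity we may assume $|y^0-\Phi|\le C\delta$. Let $z_0,\dots,z_n$ be the $\Phi$-preimages of the vertices of a regular simplex inscribed in $\partial D_{1/2}$, and put $p_i=y^0(z_i)$. Define $(y,q)\colon B_1(p)\to\R^n\times\R$ by the linear system
\begin{equation}\label{e:sys}
q_{z_i}=q-p_i\cdot y+\tfrac12|p_i|^2,\qquad i=0,\dots,n.
\end{equation}
The pair $(y^0,\frac12|y^0|^2)$ solves it up to $\alpha$, so $|y-y^0|\le C\alpha$. Thus $y$ is continuous, has error $\le C\alpha$, and satisfies $|y-\Phi|\le C\delta$. By a degree argument its image contains $D_{3/4}$.

(Step 2.) Fix $x\in B_{1/8}(p)$. For $z\in B_1(p)$, put $\bar z=y(z)-y(x)$. Let $\xi_z\in T_x$ be any vector of length $d(x,z)$ tangent to a geodesic from $x$ to $z$. We claim that
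\begin{equation}\label{e:inner}
\langle\xi_z,\xi_{z'}\rangle=\bar z\cdot\bar z'+O(\alpha).
\end{equation}
The inequality $\le$ is Toponogov comparison. For the reverse, choose $z_*,z'_*$ with $\bar z_*=-\bar z/4$ and $\bar z'_*=-\bar z'/4$. Apply (F1) to $\xi_z,\xi_{z'},\xi_{z_*},\xi_{z'_*}$ with weights $1,1,4,4$. The corresponding Euclidean sum is zero, and each term exceeds its Euclidean counterpart by at most $C\alpha$. So each term is within $C\alpha$ of its counterpart, which proves \eqref{e:inner}.

Choose $z_i^\pm$ with $\bar z_i^\pm=\pm\mathbf e_i/2$, and for $\xi\in T_x$ put $\hat\xi=\big(2\langle\xi,\xi_{z_i^+}\rangle\big)_{i=1}^n$. By \eqref{e:inner}, the directions of the $\xi_{z_i^\pm}$ give $(n,\Psi(\delta))$-strainers of every length at the vertex of $T_x$. Letting the length tend to infinity in (F2), we see that $\xi\mapsto\hat\xi$ is $2$-bi-Lipschitz. Given a unit vector $\xi$, choose $z$ with $\bar z=\hat\xi/4$. Then $\hat\xi_z=\bar z+O(\alpha)$, so $d(4\xi_z,\xi)\le C\alpha$. With \eqref{e:inner} this gives
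\[
|\hat\xi|=1+O(\alpha),\qquad \langle\xi,\xi_{z'}\rangle=\hat\xi\cdot\bar z'+O(\alpha)\quad\text{for all }z'\in B_1(p).
\]
By the first variation formula, the derivative of $q_z$ along a geodesic leaving $x$ in the direction $\xi$ is $\hat\xi\cdot(y(x)-y(z))+O(\alpha)$. Inserting this in \eqref{e:sys}, we find for the one-sided derivatives along any geodesic in $B_{1/8}(p)$ that
\begin{equation}\label{e:der}
y'=\hat\xi+O(\alpha),\qquad |y'|=1+O(\alpha),\qquad \big(q-\tfrac12|y|^2\big)'=O(\alpha).
\end{equation}
This also proves (c).

(Step 3.) The simplex spanned by the $p_i$ contains a ball $D_{4c}$. For $u\in D_{4c}$, the function $q-u\cdot y$ is a convex combination of the $q_{z_i}$ plus a constant, so it is $(1+CK)$-concave. Choose $c_0$ so that $|y|\le c$ on $B_{2c_0}(p)$, and put
\[
f=q-(\tfrac12+A\alpha)|y|^2 .
\]
Let $|b|\le c$, and let $y_0$ be the value of $y$ at an interior point of a geodesic in $B_{2c_0}(p)$. Then
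\[
f+b\cdot y=q-\big((1+2A\alpha)y_0-b\big)\cdot y-(\tfrac12+A\alpha)|y-y_0|^2+\text{const}.
\]
By \eqref{e:der}, the upper symmetric second derivative at that point is at most $1+CK-(1+2A\alpha)(1-C\alpha)$. This is $\le0$ for a suitable $A=A(n)$. Hence $\phi=f/c$ satisfies (b).

Finally, $|\phi'|\le C\alpha$ and (b) show that $y'$ oscillates by at most $C\alpha$ along each geodesic. With \eqref{e:der} this proves (a). Subtracting constants from $y$ and $\phi$ preserves (a)--(c).
\end{proof}

The computation in Step 3, applied to (a) and (b), also gives
\begin{equation}\label{e:strict}
\phi-\tfrac12|y|^2\ \text{ is $(-1+C\alpha)$-concave.}
\end{equation}
With $\mathbf 1=(1,\dots,1)$, define the \emph{concave chart}
\[
F=y+2\phi\,\mathbf 1 .
\]
It is $(1+C\alpha)$-bi-Lipschitz and its components are concave.

\begin{lemma}[Convexity in the chart]\label{l:convex}
There is $c(n)>0$ such that the following hold on open subsets of $B_{c_0}(p)$.
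\begin{enumerate}
\item[(i)] If $f$ is convex and $f-F_k$ is $c$-Lipschitz for some $k$, then $f\circ F^{-1}$ is locally convex.
\item[(ii)] If $f$ is concave and $M$-Lipschitz, then $(f+CM\phi)\circ F^{-1}$ is locally concave.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be a midpoint of nearby points $a,b$, and let $\bar m=F^{-1}\big(\frac12(F(a)+F(b))\big)$. Put
\[
t=\phi(m)-\tfrac12(\phi(a)+\phi(b)),\qquad u=y(m)-\tfrac12(y(a)+y(b)).
\]
Lemma \ref{l:chart}(b) gives $|u|\le t$. The vector $F(m)-F(\bar m)=2t\mathbf 1+u$ therefore has all components $\ge t$ and length $\le Ct$. So in (i) we have $f(\bar m)\le f(m)\le\frac12(f(a)+f(b))$. For (ii), apply (i) to the convex function $y_1-\phi-\frac c{2M}f=F_1-3\phi-\frac c{2M}f$.
\end{proof}

\begin{lemma}[Gluing]\label{l:glue}
Let $0<s<1$ and $\delta\le\delta(n,s)$. If $B_{5n}(p)$ is $\delta$-Euclidean, then
\[
\alpha(p,1)\le C(n,s)\sup_{x\in B_{4n}(p)}\alpha(x,s).
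\]
\end{lemma}

\begin{proof}
Let $\alpha$ be the supremum, and assume $\Phi(p)=0$. Take points $x_\nu$ whose $\Phi$-images form a cubical lattice of mesh $s/(100n)$ in $[-3,3]^n$. Step 1 of Lemma \ref{l:chart} gives continuous maps $y_\nu=\Phi+O(\delta)$ on $B_s(x_\nu)$ with error $\le C\alpha$. By rigidity, the maps at adjacent lattice points agree on their common domain up to a rigid motion and $O(\alpha)$. The product of these motions around a lattice square is $\mathrm{id}+O(\alpha)$.

The lattice has bounded size and its loops are generated by squares. So we can compose the $y_\nu$ with rigid motions, following a spanning tree, to arrange that all adjacent maps agree up to $O(\alpha)$. A partition of unity then gives a continuous map $y=\Phi+O(\delta)$ on $B_{5/2}(p)$ with $y=y_\nu+O(\alpha)$ on $B_{s/2}(x_\nu)$.

Thus $y$ has error $O(\alpha)$ on pairs at distance $\le s/4$. For other $a,b\in B_1(p)$, cut a geodesic $ab$ into pieces of length about $s/10$ to get $|y(a)-y(b)|\le d(a,b)+C\alpha$. For the reverse inequality, cut the segment $[y(a),y(b)]$ in the same way. It lies in the image of $y$ by a degree argument.
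\end{proof}

\begin{lemma}[Absorption]\label{l:abs}
Put $c_1=1/(10n)$. For $L\ge1$ and $m\ge0$ there are $\eta,\delta,C>0$ with the following property. If $B_1(p)$ is $\delta$-Euclidean and
\[
\alpha(x,r/L)\le\eta\,\alpha(x,r)+Ar^{-m}
\]
for all its sub-balls, then $\alpha(p,c_1)\le CA$.
\end{lemma}

\begin{proof}
Let $M<\infty$ be the supremum of $r^m\alpha(x,c_1r)$ over all sub-balls $B_r(x)$. By Lemma \ref{l:glue} with $s=1/(2L)$,
\[
\alpha(x,c_1r)\le C\sup_{x'\in B_{r/2}(x)}\alpha\Big(x',\frac{c_1r}{2L}\Big)\le C(\eta M+A)\,r^{-m},
\]
because each $B_{r/2}(x')$ is again a sub-ball. Here $C$ does not depend on $\eta$. Choose $\eta=1/(2C)$.
\end{proof}

\section{Linearized Curvature}\label{s:lin}

For a symmetric $2$-tensor $h$ on a domain in $\R^n$, let $\Rm(h)$, $\Ric(h)$ and $\Sc(h)$ be the derivatives at $t=0$ of the curvatures of $I+th$. These are constant coefficient operators, so they act on distributions. In particular $\Sc(h)=\partial_i\partial_jh_{ij}-\Delta\tr h$. For smooth $u$, direct differentiation gives
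\begin{equation}\label{e:gauss}
\Sc(du\otimes du)=(\Delta u)^2-|\nabla^2u|^2 .
\end{equation}
By mollification, $\Sc(du\otimes du)\ge0$ for every convex function $u$. From now on $L=40/c_0$.

\subsection{Linearization}

\begin{lemma}\label{l:lin}
Let $B_1(p_j)$ be $\delta_j$-Euclidean and $\alpha_j=\alpha(p_j,1)$, with $\delta_j\to0$ and $K_j/\alpha_j\to0$. Let $Y_j$ be a chart that vanishes at $p_j$ and differs by a $C\alpha_j$-Lipschitz map from a map satisfying Lemma \ref{l:chart}. Write the metric tensor in this chart as $I+\alpha_jh_j$. Along a subsequence, $h_j$ converges weak-$*$ in $L^\infty(D_{8/L})$ to some $h$, and:
\begin{enumerate}
\item[(i)] $\Rm(h)$ has nonnegative sectional curvatures. In particular it is a measure, and $|\Rm(h)|\le C\Sc(h)$.
\item[(ii)] If $\Rm(h)=0$ on $D_{3/L}$, then $\alpha(p_j,1/L)/\alpha_j\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We identify points with their coordinates and put
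\[
e_j(a,b)=\alpha_j^{-1}\big(d(a,b)^2-|a-b|^2\big).
\]
By Lemma \ref{l:chart}, $|h_j|\le C$, $|e_j|\le C|a-b|^2$, and the $e_j$ are uniformly Lipschitz. So we may assume that $h_j\to h$ weak-$*$ and $e_j\to e$ uniformly. Expanding $|\nabla q_a|^2=2q_a$ to first order in $\alpha_j$ and passing to the limit gives, for every $a$ and almost every $b$,
\begin{equation}\label{e:eik}
(b-a)\cdot\nabla_be-e=h(b)(b-a,b-a).
\end{equation}
Next let $o=\sum\lambda_ia_i$ be a convex combination. Toponogov comparison and (F1) at $o$ give
\[
\sum\lambda_i\lambda_k\,d(a_i,a_k)^2\le2\sum\lambda_i\,d(o,a_i)^2+CK_j .
\]
Euclidean distances give equality without the last term. Therefore
\begin{equation}\label{e:lss}
\sum\lambda_i\lambda_k\,e(a_i,a_k)\le2\sum\lambda_i\,e(o,a_i).
\end{equation}

Mollify $h$, and mollify $e$ by translating both variables simultaneously. The results $h^\epsilon,e^\epsilon$ still satisfy \eqref{e:eik} and \eqref{e:lss}. Integrating \eqref{e:eik} along rays from $a$ gives
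\[
e^\epsilon(a,b)=\int_0^1h^\epsilon\big(a+t(b-a)\big)(b-a,b-a)\,dt .
\]
For a tensor of the form $\nabla W+\nabla W^T$ this integral equals $2(a-b)\cdot(W(a)-W(b))$, which gives equality in \eqref{e:lss}.

After subtracting such a tensor we may use linearized normal coordinates at $o$. That is,
\[
h^\epsilon(o+x)(u,u)=-\tfrac13\mathsf R(x,u,u,x)+O(|x|^3|u|^2),\qquad \mathsf R=\Rm(h^\epsilon)(o).
\]
Then $e^\epsilon(o+a,o+b)=-\frac13\mathsf R(a,b,b,a)+O((|a|+|b|)^5)$. Apply \eqref{e:lss} to the four points $o\pm su$, $o\pm su'$ with equal weights, and let $s\to0$. We get $\mathsf R(u,u',u',u)\ge0$. Letting $\epsilon\to0$ proves (i).

In (ii), Saint-Venant's theorem gives $h^\epsilon=\nabla W+\nabla W^T$ on $D_{2/L}$ with $W$ smooth. The map $Y_j+\alpha_jW(Y_j)$ then has error at most $\alpha_j(\sup|e-e^\epsilon|+o(1))$ on $B_{1/L}(p_j)$. Let $j\to\infty$ and then $\epsilon\to0$.
\end{proof}

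\subsection{A measure that controls distortion}

\begin{proposition}\label{p:mu}
There are $\delta,c,C>0$, depending only on $n$, such that the following holds. If $B_1(p)$ is $\delta$-Euclidean, then there is a measure $\mu$ on $B_c(p)$ of mass at most $C\alpha(p,1)$ such that
\[
\dis(x,cr)\le Cr^{2-n}\mu(B_r(x))
\]
for every sub-ball $B_r(x)$ of $B_c(p)$.
\end{proposition}

\begin{proof}
Let $F$ be the concave chart of $B_1(p)$, let $g$ be its metric tensor, and put $\cT=\Sc(g)$. Fix a smooth radial function $\chi\ge0$ of integral one, supported in $D_{4/L}$ and positive on $D_{3/L}$. Put $\chi_r=r^{-n}\chi(\cdot/r)$. For a sub-ball $B_r(x)$ of $B_{c_0}(p)$, set
\[
\cT(x,r)=r^2(\cT*\chi_r)(F(x)).
\]
This quantity is scale invariant.

(Step 1.) Rescale the metric and the chart so that $r=1$ and $F(x)=0$. Put $\alpha=\alpha(x,1)$. Let $y,\phi$ be given by Lemma \ref{l:chart} for $B_1(x)$, and let $F'$ be the associated concave chart.

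By rigidity, $|F-OF'|\le C\delta$ for an orthogonal matrix $O$. The components of $F$ are concave. By Lemma \ref{l:convex}(ii), in the chart $F'$ each of them is a concave function plus a $C\delta$-Lipschitz one. A concave function that is $C\delta$-close to a linear function has gradient $C\delta$-close to it on a smaller ball. Hence $F-OF'$ is $C\delta$-Lipschitz on $B_{c_0/2}(x)$.

Now put $Y=Oy-\phi\mathbf 1$. Its components are convex by Lemma \ref{l:chart}(b), and $Y-F$ is $C\delta$-Lipschitz on $B_{c_0/2}(x)$. By Lemma \ref{l:convex}(i) for the chart $F$, the map $u=Y\circ F^{-1}$ has convex components. Moreover $|Du-I|+|u-\mathrm{id}|\le C\delta$. If $I+\alpha h$ is the metric tensor in the chart $Y$, then $|h|\le C$ and
\[
g=\sum_kdu_k\otimes du_k+\alpha\,Du^T(h\circ u)\,Du .
\]
The first term contributes nonnegatively to $\cT$ by \eqref{e:gauss}. In the second we put the derivatives on $\chi$ and change variables. This gives
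\begin{equation}\label{e:key}
\cT(x,1)\ge\alpha\big(\langle\Sc(h),\chi\rangle-C\delta\big)\ge-C\alpha .
\end{equation}

(Step 2.) For every $\eta>0$ there is $\tau(\eta)>0$ such that, if $\delta\le\tau$ and $K\le\tau\alpha$, then
\begin{enumerate}
\item[(1)] $\cT(x,1)\ge-\eta\alpha$;
\item[(2)] if $\cT(x,1)\le\tau\alpha$, then $\alpha(x,1/L)\le\eta\alpha$.
\end{enumerate}
Otherwise take counterexamples with $\tau\to0$ and apply Lemma \ref{l:lin}, which is valid for the rotated maps $Oy$. By \eqref{e:key}, a failure of (1) gives $\langle\Sc(h),\chi\rangle<0$ in the limit, contradicting part (i) of that lemma. A failure of (2) gives $\langle\Sc(h),\chi\rangle\le0$. Then $\Rm(h)=0$ on $D_{3/L}$, contradicting part (ii).

Given $\eta$, put $\tau_1=\tau(\eta/2)$, $A=L^2/\tau_1$ and $\tau_2=\min\{\tau_1,\tau(\eta/2A)\}$. Assume $\delta\le\tau_2$. We claim that, in the original scale,
\begin{equation}\label{e:decay}
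\alpha(x,r/L)\le\eta\,\alpha(x,r)+A\,\cT(x,r)+C(\eta)Kr^2 .
\end{equation}
Take $r=1$ again. If $K>\tau_2\alpha$, then \eqref{e:decay} follows from \eqref{e:key} and $\alpha(x,1/L)\le L^2\alpha$. If $\cT(x,1)>\tau_1\alpha$, it follows from the latter inequality alone. In the remaining case, $\alpha(x,1/L)\le\eta\alpha/2$ by (2) and $A\cT(x,1)\ge-\eta\alpha/2$ by (1).

(Step 3.) Fix $\eta\le1/(2L^2)$ that is admissible in Lemma \ref{l:abs} for $m=n-2$, and write $\alpha_0=\alpha(p,1)$. Let $\zeta$ be a smooth cutoff supported in $D_{c_0/4}$ and equal to $1$ on $D_{c_0/8}$. We integrate with respect to Lebesgue measure in the chart $F$. Put
\[
r_j=L^{-j}c_0/4,\qquad a_j=r_j^{-2}\int\zeta\,\alpha(\cdot,r_j).
\]
Since $|g-I|\le C\alpha_0$, we have
\begin{equation}\label{e:tel}
\Big|\int\zeta\,(\cT*\chi_{r_j})\Big|=\big|\langle\Sc(g-I),\zeta*\chi_{r_j}\rangle\big|\le C\alpha_0 .
\end{equation}
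So \eqref{e:decay} gives $a_{j+1}\le\frac12a_j+C\alpha_0$, and hence $a_j\le C\alpha_0$ for all $j$.

By \eqref{e:key}, $\cT*\chi_{r_j}\ge-Cr_j^{-2}\alpha(\cdot,r_j)$. Together with \eqref{e:tel}, this bounds the $L^1(D_{c_0/8})$ norm of $\cT*\chi_{r_j}$ by $C\alpha_0$. Thus $\cT$ is a signed measure on $D_{c_0/8}$ of total variation at most $C\alpha_0$.

Let $\mu$ be the pullback of $|\cT|+K\,dx$ to $B_{c_0/10}(p)$. For a sub-ball $B_s(x_0)$ of this ball and any sub-ball $B_r(x)$ of $B_s(x_0)$, inequality \eqref{e:decay} gives
\[
\alpha(x,r/L)\le\eta\,\alpha(x,r)+Cr^{2-n}\mu(B_s(x_0)).
\]
Lemma \ref{l:abs} yields $\alpha(x_0,c_1s)\le Cs^{2-n}\mu(B_s(x_0))$. Lemma \ref{l:chart}(a) completes the proof.
\end{proof}

\subsection{Radial functions}

The next estimate will be applied to multiples of squared distance functions.

\begin{proposition}\label{p:radial}
For $\vartheta>0$ there are $\delta,C>0$, depending on $n$ and $\vartheta$, such that the following holds. Let $B_1(p)$ be $\delta$-Euclidean, let $E\ge0$ and $\lambda_a\in[0,1]$, and let $\psi_0,\dots,\psi_{n-2}$ be $2$-Lipschitz functions on $B_1(p)$. Assume that
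\begin{enumerate}
\item[(i)] $\psi_a$ is $(\lambda_a+E)$-concave, and $\sigma_a=n(\lambda_a+E)\cH^n-\Delta\psi_a$ is a nonnegative measure;
\item[(ii)] $|\nabla\psi_a|^2-2\lambda_a\psi_a$ is constant a.e.;
\item[(iii)] $|\sum t_a\nabla\psi_a|\ge\vartheta|t|$ a.e., for all $t\in\R^{n-1}$.
\end{enumerate}
Then $\alpha(p,c_1)\le C\Sigma$, where $\Sigma=\sum_a\sigma_a(B_1(p))+E+K$.
\end{proposition}

\begin{proof}
It suffices to show that for each $\eta>0$ there is $\tau>0$ such that
\begin{equation}\label{e:imp}
\delta\le\tau\ \text{ and }\ \Sigma\le\tau\alpha(p,1)\quad\Longrightarrow\quad\alpha(p,1/L)\le\eta\,\alpha(p,1).
\end{equation}
Indeed, this gives $\alpha(p,1/L)\le\eta\alpha(p,1)+L^2\Sigma/\tau$ whenever $\delta\le\tau$. The hypotheses pass to a rescaled sub-ball of radius $r$ with the functions $\psi_a/r$, and $\Sigma$ is multiplied by at most $r^{1-n}$. So Lemma \ref{l:abs} applies with $m=n-1$.

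Suppose that \eqref{e:imp} fails along a sequence with $\tau\to0$. Work in the concave charts, with coordinate $x$ and metric tensors $I+\alpha_jh_j$, and let $h$ be the limit from Lemma \ref{l:lin}. Fix $a$, drop it from the notation, and normalize $\psi(p)=0$.

By \eqref{e:strict}, the function $\psi+\lambda'(\phi-\frac12|y|^2)$ is concave for some $\lambda'=\lambda+O(\alpha_j)$. By Lemma \ref{l:convex}(ii), we can therefore write
\[
\psi=\tfrac\lambda2|x|^2+u+(\text{a $C\alpha_j$-Lipschitz function}),
\]
where $u$ is concave in the chart. Test the equation in (i) with a cutoff function. Since the metric tensor is $I+O(\alpha_j)$ and $\Sigma\le\alpha_j$, the Euclidean Laplacian of $u$ has mass $O(\alpha_j)$ on $D_{6/L}$. As $u$ is concave, $\nabla u$ oscillates by $O(\alpha_j)$ on $D_{4/L}$. Thus on $D_{4/L}$
\[
\psi=\tfrac{\lambda_j}2|x|^2+b_j\cdot x+\alpha_jf_j ,
\]
where $f_j(0)=0$ and the $f_j$ are uniformly Lipschitz.

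Pass to limits $\lambda,b,f$, and put $V=\lambda x+b$. The first order terms of (ii) and (i) give, in the sense of distributions,
\begin{align*}
P&:=2V\cdot\nabla f-h(V,V)-2\lambda f=\text{const},\\
Q&:=\Delta f+\tfrac12V\cdot\nabla\tr h-\operatorname{div}(hV)=0 .
\end{align*}
For a smooth metric $g$ and a smooth function $\psi$, Bochner's formula reads
\[
\tfrac12\Delta\big(|\nabla\psi|^2-2\lambda\psi\big)=|\nabla^2\psi-\lambda g|^2+\lambda(\Delta\psi-n\lambda)+\langle\nabla\psi,\nabla\Delta\psi\rangle+\Ric(\nabla\psi,\nabla\psi).
\]
Its linearization at $g=I$, $\psi=\frac\lambda2|x|^2+b\cdot x$ is
\[
\tfrac12\Delta P=\lambda Q+V\cdot\nabla Q+\Ric(h)(V,V).
\]
This is a linear differential identity in $(h,f)$ with polynomial coefficients, so it holds for distributions. Hence $\Ric(h)(V,V)=0$.

We have obtained $n-1$ such fields $V_a$, and by (iii) they are linearly independent at every point of $D_{4/L}$. Consider the density of $\Rm(h)$ with respect to $|\Rm(h)|$. It has nonnegative sectional curvatures, and its Ricci form vanishes on a hyperplane. Every $2$-plane meets this hyperplane in a nonzero vector, so all sectional curvatures vanish. Thus $\Rm(h)=0$ on $D_{4/L}$, and Lemma \ref{l:lin}(ii) gives a contradiction.
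\end{proof}

\section{Packing Estimates}\label{s:pack}

Until Subsection \ref{ss:cons}, the space $X\in\Alex^n(-K)$ has no boundary.

\subsection{Unwrapping a collapsed ball}

\begin{lemma}\label{l:cover}
For each $\delta>0$ there are $\delta_1,c>0$ with the following property. Suppose that $K\le\delta_1$ and that $B_1(x)$ is $(n-1,\delta_1)$-splitting. Then there are an open set $U\supset B_{100c}(x)$ and a normal covering $\pi\colon\tilde U\to U$, with deck group trivial or $\mathbb Z$, such that $B_c(\tilde x)$ is $\delta$-Euclidean for each lift $\tilde x$ of $x$.
\end{lemma}

\begin{proof}
Suppose that $(X_j,x_j)$ is a counterexample with $\delta_1=c=1/j$. Pass to a limit, and multiply the metrics by factors tending to infinity slowly. We may then assume that $(X_j,x_j)$ converges to a cone $\R^{n-1}\times Z$, where $Z$ is a line, a ray or a point. It suffices to find coverings with $\delta$-Euclidean balls of a fixed radius in the new metrics. A ray is excluded by Perelman's stability theorem \cite{Pe1}, since $\partial X_j=\varnothing$. For a line, (F2) applies with the trivial covering.

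Let $Z$ be a point. An $(n-1)$-strainer map $G$, normalized by $G(x_j)=0$, is then an $o(1)$-isometry on $B_{300}(x_j)$. Let $U$ be the component of $\{|G|<100\}\cap B_{200}(x_j)$ containing $x_j$. The map $G|_U$ is proper and regular. By Perelman's fibration theorem \cite{Pe2}, $U$ is homeomorphic to the product of an open $(n-1)$-ball with the fiber $\Gamma$, which is a finite connected graph. Interior points with sufficiently good $(n-1)$-strainers are manifold points \cite[\S12]{BGP}. So $\Gamma$ is a circle.

Let $\tilde U$ be the universal cover of $U$. By (F6), comparison holds in $B_{2s}(\tilde x)$ for a fixed $s>0$. Take strainer points $a_i^\pm$, $i<n$, at distance $s$ from $x_j$, and lift geodesics to them starting at $\tilde x$. Lifting does not decrease distances, so the endpoints $\tilde a_i^\pm$ form an $(n-1,o(1))$-strainer at $\tilde x$.

Fix $t\ll s$. The lift of the fiber through $x_j$ is closed, connected and noncompact, and it lies within $o(1)$ of the orbit of $\tilde x$. So there is a geodesic of length $2t+o(1)$ from $\tilde x$ to another point of this orbit. Let $m$ be its midpoint. For $a\in B_2(x_j)$, the function $q_a\circ\pi$ is $2$-concave on this geodesic and has equal values at its ends. Hence
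\[
q_a(\pi m)\ge q_a(x_j)-t^2-o(1).
\]
Choose $a$ at distance $1$ from $x_j$, in the direction of $\pi m$ in the limit $\R^{n-1}$. This gives $d(\pi m,x_j)\le2t^2+o(1)$.

Move the geodesic by a deck transformation so that its midpoint is within $2t^2+o(1)$ of $\tilde x$. Its endpoints $\tilde a_n^\pm$ lie over $x_j$, so they are at distance $\ge s$ from each $\tilde a_i^\pm$ with $i<n$. We have obtained an $(n,\Psi(t)+o(1))$-strainer at $\tilde x$ of length about $t$. For small $t$, (F2) gives the required ball.
\end{proof}

\subsection{The local packing estimate}

Fix $\vartheta=1/(100\sqrt n)$ and $c_2=1/(1000n)$. Choose $\delta$ for Proposition \ref{p:mu} and for Proposition \ref{p:radial} with the constant $\vartheta/2$. Then choose $\delta_1$ by Lemma \ref{l:cover}. For a disjoint family of balls $B_{r_i}(x_i)$, define the measure
\[
\nu=\sum_iv_i\,\dis(x_i,\beta v_ir_i)\,r_i^{n-2}\,\delta_{x_i}.
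\]

\begin{lemma}[Local packing estimate]\label{l:local}
There are $c_3,\beta>0$, depending only on $n$, such that the following holds. Let $K\le\delta_1$ and $R\le1$, and let $B_{R/2}(x)$ be $(n-1,\delta_1)$-splitting. Assume that $r_i\le2c_3R$ whenever $x_i\in B_{c_3R}(x)$. Then
\begin{equation}\label{e:plain}
\nu(B_{c_3R}(x))\le CR^{n-2}.
\end{equation}
Suppose also that points $w_0,\dots,w_{n-2}$ satisfy $R/2\le d(x,w_a)\le4\Lambda R$ for some $\Lambda\ge1$, and that $|\sum t_a\nabla d_{w_a}|\ge\vartheta|t|$ a.e.\ on $B_{c_2R}(x)$. Then
\begin{equation}\label{e:fine}
\nu(B_{c_3R}(x))\le C(n,\Lambda)\,R^{n-2}\Big(R^2+R^{-n}\sum_a\sigma_{w_a}(B_{R/4}(x))\Big).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{l:cover} gives a covering with a $\delta$-Euclidean ball $B_\ell(\tilde x)$, where $\ell=cR\le c_2R$. Apply Proposition \ref{p:mu} to $B_{c_1\ell}(\tilde x)$. The resulting measure $\mu$ has mass at most $C\ell^{n-2}\alpha(\tilde x,c_1\ell)$. Choose $c_3$ so that its domain contains $B_{10c_3R}(\tilde x)$.

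Let $m\ge1$ be the number of lifts of $x$ in $B_{c_3R}(\tilde x)$. Each $x_i\in B_{c_3R}(x)$ has at least $m$ lifts in $B_{2c_3R}(\tilde x)$. On the other hand, $B_\ell(\tilde x)$ and its double are covered by boundedly many sets of diameter less than $c_3R$. So each point of $X$ has at most $Cm$ lifts in $B_\ell(\tilde x)$.

Fix one of the lifts $\tilde x_i$ above, and let $M_i$ be the number of lifts of $x_i$ within distance $2r_i$ of it. Every point of $B_{r_i}(x_i)$ has at least $M_i$ lifts in $B_{3r_i}(\tilde x_i)$. Comparing volumes gives $M_i\le C/v_i$. A nontrivial deck transformation has infinite order, so it must move $\tilde x_i$ by at least $cv_ir_i$. For small $\beta$, the map $\pi$ is therefore an isometry from $B_{\beta v_ir_i}(\tilde x_i)$ onto $B_{\beta v_ir_i}(x_i)$. Hence
\[
\dis(x_i,\beta v_ir_i)\,r_i^{n-2}\le C\mu(B_{r_i}(\tilde x_i)).
\]
For fixed $i$, the lifted balls $B_{r_i}(\tilde x_i)$ overlap at most $C/v_i$ times. For different $i$ they are disjoint. Summing over the lifts and over $i$, we get
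\begin{equation}\label{e:mult}
m\,\nu(B_{c_3R}(x))\le CR^{n-2}\alpha(\tilde x,c_1\ell).
\end{equation}
This proves \eqref{e:plain}.

For \eqref{e:fine}, rescale $B_\ell(\tilde x)$ to unit size and put
\[
\psi_a=\frac{q_{w_a}\circ\pi}{\ell\,d(x,w_a)},\qquad\lambda_a=\frac{\ell}{d(x,w_a)},\qquad E=25\Lambda^2R^2 .
\]
These satisfy the hypotheses of Proposition \ref{p:radial} with the constant $\vartheta/2$. Moreover
\[
\Sigma\le Cm\,R^{-n}\sum_a\sigma_{w_a}(B_\ell(x))+C(\Lambda)R^2 .
\]
Insert the conclusion of that proposition in \eqref{e:mult} and divide by $m$.
\end{proof}

\subsection{Summation}

\begin{proof}[Proof of Theorem \ref{t:dis}]
We may assume that the family is finite. By Bishop--Gromov comparison and the monotonicity of $\dis$, replacing each $r_i$ by a radius in $[cr_i,r_i]$ affects only $\beta$ and $C$. So after rescaling and covering we may assume that $X\in\Alex^n(-K)$, with $K$ as small as needed.

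We choose constants in the following order. Let $\delta_1'$ correspond to $\delta_1$ in (F4). Let $\beta_1\le1$ and $N$ be given by (F5) for $k=n-2$ and $\epsilon=\delta_1'/2$, and put $\Lambda=20/\beta_1$. Next choose $\delta_2$ and $\tau'$ small, as required in Steps 2 and 3. Put $\tau=\tau'/(100\Lambda)$, and choose $K$ last. Define
\[
\rho'=\rho_{n-2,\delta_2},\qquad\rho''=\rho_{n-1,\delta_1},\qquad\rho=\min\{\rho'',\tau\rho'\}.
\]
When $n=2$, we have $\rho'\equiv\frac1{10}$, and the map $G$ below is constant.

(Step 1.) If $A$ is a large constant, then \eqref{e:rho} and Theorem \ref{t:LN}, with $k=n-2$ and $k=n-3$, show that the balls with $r_i>A\rho(x_i)$ satisfy $\sum r_i^{n-2}\le C$. We discard these, and shrink the others so that $r_i\le c_3\rho(x_i)$.

Theorem \ref{t:LN} has a second consequence. Suppose that the balls $B_{c\rho'(x)}(x)$ are disjoint, for $x$ in some subset of $B_1(p)\cap\{\rho'>0\}$. For $n\ge3$, by \eqref{e:rho} and volume doubling, at most $Ct^{3-n}$ of these points have $t<\rho'(x)\le2t$. Summing over dyadic $t$ gives
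\begin{equation}\label{e:whit}
\sum_x\rho'(x)^{n-2}\le C ,
\end{equation}
which is also clear for $n=2$.

Let $\cW\subset B_1(p)\cap\{\rho>0\}$ be a maximal set for which the balls $B_{c_3\rho(x)/5}(x)$ are disjoint. The balls $B^x=B_{c_3\rho(x)}(x)$, $x\in\cW$, cover the support of $\nu$, and Lemma \ref{l:local} applies to each with $R=\rho(x)$. By \eqref{e:plain} and \eqref{e:whit}, those with $\rho(x)=\tau\rho'(x)$ have total $\nu$-measure at most $C$.

Cover $B_1(p)\cap\{\rho'>0\}$ in the same way by balls $B_s(o)$ with $s=\tau'\rho'(o)$. By \eqref{e:whit}, $\sum s^{n-2}\le C$. Fix one such ball, and let $\cW'$ be the finite set of $x\in\cW\cap B_s(o)$ with $\rho(x)=\rho''(x)<\tau\rho'(x)$ and $\nu(B^x)>0$. It remains to prove
\begin{equation}\label{e:goal}
\sum_{x\in\cW'}\nu(B^x)\le Cs^{n-2}.
\end{equation}

(Step 2.) For small $\delta_2$ and $\tau'$, there is an $(n-2)$-strainer map $G$ near $o$ to which (F2) and (F5) apply at the scale $s$. For $x\in\cW'$ we have $\Lambda\rho(x)\le s/50$, and $x\in\cS^{n-2}_{\delta_1',10\rho(x)}$ by \eqref{e:rho}.

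Let $z\in\R^{n-2}$ satisfy $|z-G(x)|\le2\Lambda\rho(x)$. Translations of $\R^{n-2}\times Z$ are isometries, and $G$ is open. So by the last part of (F2), if $\delta_2$ and $\tau'$ are small enough, there is a point $x_z$ with
\[
G(x_z)=z,\qquad d(x,x_z)\le3\Lambda\rho(x),\qquad x_z\in\cS^{n-2}_{\delta_1'/2,\,10\rho(x)} .
\]
Now fix $z$, and go through the balls $B_{\Lambda\rho(x)/2}(x_z)$ in order of increasing radius. Keep a ball if it misses all those already kept. By (F5), the set $Z_z$ of centers of the kept balls has at most $N$ elements. For each $x$ under consideration there is a point
\[
w(x,z)\in Z_z\subset G^{-1}(z)\qquad\text{with}\qquad d(x,w(x,z))\le4\Lambda\rho(x).
\]

For $x\in\cW'$, $R=\rho(x)$ and $w\in X$, define
\[
H(x,w)=\begin{cases}1,&d(x,w)<R/2,\\ R^2+R^{-n}\sigma_w(B_{R/4}(x)),&R/2\le d(x,w)\le4\Lambda R,\\ 0,&\text{otherwise.}\end{cases}
\]
We claim that for every $w$,
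\begin{equation}\label{e:carl}
\sum_{x\in\cW'}H(x,w)\le C .
\end{equation}
In the first case $\rho(x)$ is comparable to $\rho(w)$, so there are boundedly many such $x$. In the second case there are boundedly many $x$ for each dyadic range of $R$, and $B_{R/4}(x)\subset\{R/4\le d_w\le5\Lambda R\}$. So \eqref{e:carl} follows from \eqref{e:sigma}.

(Step 3.) Fix $x\in\cW'$ and put $R=\rho(x)$. Take $z_0$ within $c_2R$ of $G(x)$. For $1\le a\le n-2$, take $z_a$ within $c_2R$ of $G(x)+\Lambda R\,\mathbf e_a$. Put $w_a=w(x,z_a)$. We claim that
\begin{equation}\label{e:tuple}
\nu(B^x)\le CR^{n-2}\sum_{a=0}^{n-2}H(x,w_a).
\end{equation}
If some $d(x,w_a)<R/2$, this is \eqref{e:plain}. Otherwise it follows from \eqref{e:fine}, once we check that the gradients are independent.

At almost every $x'\in B_{c_2R}(x)$, the unit vectors $\xi_a=\nabla d_{w_a}$ exist and $dG$ is linear. The derivative of $G$ is almost constant along a geodesic from $w_a$ to $x'$. Hence $dG(\xi_a)$ is as close as we like to $(G(x')-z_a)/d(x',w_a)$. By the choice of $c_2$, we get
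\[
|dG(\xi_0)|\le\tfrac1{40n},\qquad|dG(\xi_a)+b_a\mathbf e_a|\le\tfrac1{40n}\quad(a\ge1),
\]
where $b_a=\Lambda R/d(x',w_a)\ge\frac15$. Write $t=(t_0,t')$. Since $\|dG\|\le2$,
\[
\Big|\sum t_a\xi_a\Big|\ge\max\Big\{\frac{|t'|}{10}-\frac{|t|}{80\sqrt n},\ |t_0|-\sqrt n\,|t'|\Big\}\ge\vartheta|t| .
\]
For the last inequality, use the first term if $|t'|\ge|t|/(4\sqrt n)$ and the second otherwise. This proves \eqref{e:tuple}.

Finally, take a lattice $\epsilon\mathbb Z^{n-2}$ with $\epsilon$ much smaller than every $\rho(x)$, $x\in\cW'$. The ball allowed for each $z_a$ contains at least $c(R/\epsilon)^{n-2}$ lattice points. Choose $z_a$ among them to minimize $H(x,w(x,z))$. Then \eqref{e:tuple} gives
\[
\nu(B^x)\le C\epsilon^{n-2}\sum_z\sum_{w\in Z_z}H(x,w),
\]
where $z$ runs over the lattice points within $3s$ of $G(o)$. Sum over $x$, and use \eqref{e:carl} and $|Z_z|\le N$. This proves \eqref{e:goal}.
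\end{proof}

\subsection{Proofs of the remaining results}\label{ss:cons}

Let $\hat X$ be the double of $X$, with $\hat X=X$ if $\partial X=\varnothing$. It belongs to $\Alex^n(-1)$ and has no boundary \cite{Pe1}.

\begin{lemma}\label{l:double}
If $x\in\cS^{n-2}_{\epsilon,r}(X)$, then $\dis_{\hat X}(x,100r)\ge c(n)\epsilon$.
\end{lemma}

\begin{proof}
Every ball is $(n-1,2)$-splitting. So it suffices to assume that $B_{100r}(x)\subset\hat X$ has a $(1+\eta)$-bi-Lipschitz chart $y$ with $\eta$ small, and to show that $B_r(x)\subset X$ is $(n-1,C\eta)$-splitting. This is clear if $d(x,\partial X)\ge2r$.

Otherwise normalize $y(o)=0$ at a nearest boundary point $o$, and let $\iota$ be the reflection of $\hat X$. By rigidity, $y\circ\iota\circ y^{-1}$ is within $C\eta r$ of an orthogonal involution $J$ on $D_{50r}$. Since $X=\hat X/\iota$, the ball $B_r(x)$ is $C\eta r$-close to a ball in $\R^n/J$. The image of $\partial X$ in $D_{50r}$ lies within $C\eta r$ of the fixed space of $J$. If that space had codimension at least two, we could join some point $a$ to $\iota a$ without meeting $\partial X$, which is impossible. So $\R^n/J$ is $\R^n$ or a half-space, and both split off $\R^{n-1}$.
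\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pack}]
The balls remain disjoint in $\hat X$, and their volumes do not decrease. Apply Theorem \ref{t:dis} and Lemma \ref{l:double}, dividing $\beta$ by $100$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:meas}]
Put $f(x)=\lim_{r\to0}\dis_{\hat X}(x,r)$, an upper semicontinuous function. We first show that
\begin{equation}\label{e:int}
\int_{B_1(p)}f\,d\cH^{n-2}\le C(n).
\end{equation}
After a fixed rescaling, Lemma \ref{l:cover} gives $\{f>\delta\}\subset\cS^{n-2}_{\delta_1}(\hat X)$. So this set has bounded measure by Theorem \ref{t:LN}. At all other points, sufficiently small balls have volume ratio at least $c(n)$.

Let $A_j=\{2^{-j-1}\delta<f\le2^{-j}\delta\}\cap B_1(p)$ for $j\ge0$. Theorem \ref{t:dis}, applied to fine Vitali coverings, shows that each $A_j$ has finite measure. Take compact subsets $A_j'\subset A_j$ for finitely many $j$. They lie at positive distances from each other, so fine Vitali coverings of them form a single disjoint family. Theorem \ref{t:dis} gives $\sum2^{-j}\cH^{n-2}(A'_j)\le C$, and \eqref{e:int} follows by inner regularity.

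Now let $\epsilon(x)$ be the infimum of those $\epsilon$ for which some ball $B_r(x)\subset X$ with $r\le1$ is $(n-1,\epsilon)$-splitting. This function is upper semicontinuous, and $\epsilon(x)\le Cf(x)$ by Lemma \ref{l:double}. We have $\epsilon(x)\ge\epsilon$ on $\cS^{n-2}_\epsilon$, and $2^{-j-1}\le\epsilon(x)\le2^{-j}$ on the $j$-th set in \eqref{e:c2}. So \eqref{e:int} implies \eqref{e:c1} and \eqref{e:c2}. If $\partial X=\varnothing$, then $\theta\le Cf$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:mm}]
The integrand is at most $C\dis(x,r)$. Let $t=C(n,v)r$, with the constant so large that $\beta t^{1-n}\cH^n(B_t(x))\ge r$ for $x\in B_1(p)$ whenever $t\le1$. If $t>1$, the estimate is trivial. Otherwise cover $B_1(p)$ by $t$-balls about a maximal $t$-separated set. In each of them choose a point $x_i\in B_1(p)$ at which the integrand is at least half its supremum there. The balls $B_t(x_i)$ split into $C(n)$ disjoint families. By Theorem \ref{t:dis}, the integral is at most $Ct^n\sum\dis(x_i,r)\le C(n,v)t^2$.
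\end{proof}

\section{Sharpness of the Estimates}\label{s:sharp}

Let $P\subset\R^2$ be the regular $N$-gon inscribed in the circle of radius $\frac12$ about $0$, with $N\ge4$. Put $X=P\times\R^{n-2}\in\Alex^n(0)$. Let $x$ lie on one of its $N$ faces of codimension two. We claim that $x\in\cS^{n-2}_{c/N}$.

Suppose that $B_r(x)$ is $(n-1,\epsilon)$-splitting, with $r\le1$ and $\epsilon$ small. The point corresponding to $x$ in the product is within $r/2$ of the center, because it is an approximate midpoint of each diameter in the Euclidean directions. Consider the flat $(n-1)$-disk of radius $r/4$ about this point. It gives a map $f$ from the disk into $X\subset\R^n$, with $f(0)=x$, which changes distances by $O(\epsilon r)$. By the parallelogram law in the product,
\[
|u-f(t)|^2+|u-f(-t)|^2-2|u-x|^2=2|t|^2+O(\epsilon r^2)\qquad\text{for all }u\in B_r(x).
\]
The ball $B_r(x)$ contains a Euclidean ball of radius $cr$. Varying $u$ in it gives $f(t)+f(-t)=2x+O(\epsilon r)$.

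Now $X$ lies in a wedge of angle $\pi-2\pi/N$ whose edge passes through $x$. So every $f(t)$ is within $CN\epsilon r$ of this edge, which is a copy of $\R^{n-2}$. If $\epsilon\le c/N$, we obtain an almost isometric map from an $(n-1)$-disk into $\R^{n-2}$, which is impossible. This proves the claim.

Thus $\cH^{n-2}(\cS^{n-2}_\epsilon\cap B_1(0))\ge c\,\epsilon^{-1}$ for $\epsilon=c/N$. Packing the codimension two faces by balls of radius $c/N$ also gives $\sum v_ir_i^{n-2}\ge c\,\epsilon^{-1}$. Hence the dependence on $\epsilon$ in Theorems \ref{t:pack} and \ref{t:meas} is optimal in every dimension.

\end{document}
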